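\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Sm}{\mathcal S}
\newcommand{\Pu}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}
\title[Punctual divisors on the smoothable component]
{Punctual divisors on the smoothable component of Hilbert schemes
and the failure of stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

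\begin{abstract}
We determine the dimension of the space of smoothable subschemes
of length $n$ supported at a point of a smooth $d$-dimensional
variety, for all $d \ge 3$ and all $n$ beyond an absolute constant.
It equals $d(n-1)-1$, the largest value possible.

It follows that the boundary of the smoothable component of the
Hilbert scheme of $n$ points has at least $cn^{4/3}$ irreducible
components, with $c>0$. We deduce that the stabilization given by
G\"ottsche's formula for surfaces fails for every smooth variety of
dimension at least three: the normalized classes of the smoothable
components diverge in the completed Grothendieck ring, and in the
projective case their second intersection Betti numbers tend to
infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth irreducible quasi-projective complex variety of
dimension $d$. The \emph{smoothable component} $\Sm_n(X)$ of the
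Hilbert scheme $X^{[n]}$ is the closure of the locus of reduced
subschemes. It is a variety of dimension $nd$, and the Hilbert--Chow
morphism maps it birationally onto the symmetric product $X^{(n)}$.
The fibers of this morphism are products of the \emph{punctual loci}
\[
\Pu_{n,d}=\{W\in \Sm_n(\Aff^d)\mid W
\text{ is supported at the origin}\}.
\]
For $n\ge2$, the translates of $\Pu_{n,d}$ sweep out a proper closed
subset of $\Sm_n(\Aff^d)$, and $\Pu_{n,d}$ contains the curvilinear
subschemes. Therefore
\begin{equation}\label{bounds}
(d-1)(n-1)\le \dim \Pu_{n,d}\le d(n-1)-1.
\end{equation}

For surfaces the picture is classical. The Hilbert scheme is smooth
and irreducible, and the non-reduced subschemes form an irreducible
divisor \cite{Fog}. The lower bound in \eqref{bounds} is an equality
\cite{Bri}. Thus the locus where $j$ points collide has codimension
$j-1$, and only collisions of bounded size affect a given
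cohomological degree. This is why the Betti numbers computed by
G\"ottsche \cite{Got} become independent of $n$. Vakil and Wood
\cite{VW} made a systematic study of such stabilization for spaces
of points, in the Grothendieck ring of varieties as well as in
topology.

For $d\ge3$ and large $n$, the scheme $X^{[n]}$ has components of
dimension greater than $nd$ \cite{Ia1}, so the natural space to
compare with $X^{(n)}$ is $\Sm_n(X)$. Two questions arise. What is
the dimension of $\Pu_{n,d}$? Do the varieties $\Sm_n(X)$ stabilize
as they do for surfaces? Iarrobino \cite{Ia2} showed that a punctual
complete intersection need not be a limit of curvilinear schemes.
Complete intersections of $d$ equations of equal order give families
in $\Pu_{n,d}$ of dimension asymptotic to $(d-1/(d-1)!)\,n$, which
lies strictly between the bounds \eqref{bounds}. The smoothable
algebras with certain Hilbert functions $(1,d,e)$ were studied in
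\cite{CEVV, EV}. Stabilization with $n$ fixed and $d\to\infty$ is
treated in \cite{HJNTY, AGMMR}. To our knowledge, both questions have
remained open for each fixed $d\ge3$.

We answer the first question for all large $n$
(Theorem~\ref{th:dimension}).

\begin{theorem}\label{intro1}
There are absolute constants $n_0$ and $c>0$ such that
\[
\dim \Pu_{n,d}=d(n-1)-1
\]
for all $d\ge3$ and $n\ge n_0$, and such that $\Pu_{n,d}$ has at
least $cn^{1/3}$ irreducible components of this dimension.
\end{theorem}

In other words, the collision of all $n$ points is a condition of
codimension one on $\Sm_n(X)$. This leads to a negative answer to the
second question (Theorems~\ref{th:boundary} and~\ref{th:unstable}).
Write $\mathbb L$ for the class of $\Aff^1$, and
$\widehat{\mathcal M}$ for the completion of
$K_0(\mathrm{Var}_\C)[\mathbb L^{-1}]$ with respect to dimension.

\begin{theorem}\label{intro2}
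There is an absolute constant $c'>0$ with the following property.
Let $X$ be a smooth irreducible quasi-projective variety of dimension
$d\ge3$.
\begin{enumerate}
\item[{\rm (i)}] For large $n$, the non-reduced locus in $\Sm_n(X)$
has at least $c'n^{4/3}$ irreducible components of codimension one.
\item[{\rm (ii)}] The sequence $[\Sm_n(X)]\,\mathbb L^{-nd}$ has no
limit in $\widehat{\mathcal M}$. Its virtual Poincar\'e series
already diverge.
\item[{\rm (iii)}] If $X$ is projective, then
$\dim IH^2(\Sm_n(X))\ge c'n^{4/3}$ for large $n$.
\end{enumerate}
\end{theorem}

The proof has two steps. Shrinking a finite set $Z\subset\Aff^d$ to
the origin produces the scheme defined by the top degree forms of its
equations. We call $Z$ \emph{rigid} if, to first order, this scheme
determines $Z$ up to translation and dilation. We first show that one
rigid set of $n$ points, however special its position, forces
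equality in the upper bound of \eqref{bounds}. We then construct
rigid subsets of $\Aff^3$ of every large cardinality.

Several ingredients have precedents. The degeneration of points to
their top degree forms is used in \cite{CEVV, EV}. Tangent vectors of
negative degree are central to the work of Pinkham \cite{Pin} on
cones, and to the construction of non-smoothable components in
\cite{IE, Jel}. Our first step uses the variation of quotients by
$\C^*$ in the form found in \cite{Tha}. The second starts from the
interpolation sets of Chung and Yao \cite{CY}, and its linear algebra
is modelled on the stresses and parallel redrawings of rigidity theory
\cite{Whi}.

Here is the plan of the paper. In Sect.~\ref{sect_rigid}, we
introduce rigid sets and attach a divisor to each of them. In
Sect.~\ref{sect_three}, we construct rigid sets in $\Aff^3$.
Theorem~\ref{intro1} is proved in Sect.~\ref{sect_dim}, together with
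an application to the ideal generated by alternating polynomials.
Theorem~\ref{intro2} is proved in Sect.~\ref{sect_stab}.

\medskip\noindent
{\bf Conventions:} We work over $\C$. Subsets of Hilbert schemes
carry their reduced structure, and cohomology has rational
coefficients. We put $R=\C[x_1,\ldots,x_d]$, and write $R_{\le e}$
and $R_{<e}$ for the polynomials of degree at most $e$ and less than
$e$. The Hilbert function of a finite local algebra with maximal ideal
$\mathfrak m$ is $j\mapsto\dim\mathfrak m^j/\mathfrak m^{j+1}$. Its
\emph{socle degree} is the largest $j$ with $\mathfrak m^j\neq0$.

\section{Rigid sets and divisors in $\Sm_n(\Aff^d)$}
\label{sect_rigid}

\subsection{Preliminaries}

Let $Z\subset\Aff^d$ be a set of $n\ge2$ distinct points, with ideal
$I(Z)$. Let $\ini(Z)\subset R$ be the homogeneous ideal spanned by the
top degree forms of the elements of $I(Z)$. It defines the limit of
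the sets $tZ$ as $t\to0$, and
\begin{equation}\label{hilbfun}
\dim \bigl(R_{<e}|_Z\bigr)=\dim\,(R/\ini(Z))_{<e}
\end{equation}
for every $e$.

A \emph{motion} of $Z$ is a family $\xi=(\xi_z)_{z\in Z}$ of tangent
vectors $\xi_z\in T_z\Aff^d$. For $f\in R$, let $\xi f$ be the
function $z\mapsto\xi_z(f)$ on $Z$. A motion is \emph{trivial} if
$\xi_z=v+\epsilon z$ for some $v\in\C^d$ and $\epsilon\in\C$.

\begin{definition}
Let $K(Z)$ be the space of motions $\xi$ such that
\[
\xi f\in R_{<e}|_Z\qquad\text{for all } e\ge1
\text{ and all } f\in I(Z)\cap R_{\le e}.
\]
By Euler's formula, $K(Z)$ contains the trivial motions. We say that
$Z$ is \emph{rigid} if it contains no others.
\end{definition}

\begin{lemma}\label{tangent}
Let $\Sigma$ be a subvariety of the space of $n$-point subsets of
$\Aff^d$ which contains $Z$. If $\ini(Z')=\ini(Z)$ for all
$Z'\in\Sigma$, then $T_Z\Sigma\subset K(Z)$.
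\end{lemma}
\begin{proof}
After an \'etale base change we may number the points. Let
$f\in I(Z)$ have degree $e$. Choose $g_1,\ldots,g_r\in R_{<e}$ whose
restrictions form a basis of $R_{<e}|_Z$. For $Z'\in\Sigma$, some
element of $I(Z')$ has the same top degree form as $f$. Hence
$f|_{Z'}\in R_{<e}|_{Z'}$, and this space has dimension $r$ by
\eqref{hilbfun}. So
\[
g_1|_{Z'}\wedge\cdots\wedge g_r|_{Z'}\wedge f|_{Z'}=0
\qquad\text{in }\textstyle\bigwedge^{r+1}\C^n
\]
for all $Z'\in\Sigma$. Differentiate along $\xi\in T_Z\Sigma$. Since
$f|_Z=0$, we get $g_1|_Z\wedge\cdots\wedge g_r|_Z\wedge\xi f=0$, that
is, $\xi f\in R_{<e}|_Z$.
\end{proof}

\begin{lemma}\label{embed}
A rigid subset of $\Aff^3$ remains rigid in
$\Aff^d=\Aff^3\times\Aff^{d-3}$ when placed in $\Aff^3\times\{0\}$.
\end{lemma}
\begin{proof}
Let $\xi\in K(Z)$, computed in $\Aff^d$. For $j>3$ we have
$x_j\in I(Z)$, so $\xi x_j$ is constant. After subtracting a
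translation, $\xi$ is tangent to $\Aff^3$. Apply the definition of
$K(Z)$ to the polynomials $f\in\C[x_1,x_2,x_3]$ vanishing on $Z$, and
put $x_4=\cdots=x_d=0$ in the polynomials representing $\xi f$. This
shows that $\xi$ belongs to $K(Z)$ computed in $\Aff^3$. Hence it is
trivial.
\end{proof}

\subsection{The divisor attached to a rigid set}

\begin{theorem}\label{th:criterion}
Let $Z\subset\Aff^d$ be a rigid set of $n\ge2$ points. Then
$\Pu_{n,d}$ has an irreducible component of dimension $d(n-1)-1$
whose general member has the Hilbert function of $R/\ini(Z)$.
\end{theorem}
\begin{proof}
Translation gives $\Sm_n(\Aff^d)\cong\Aff^d\times\Sm^0$, where
$\Sm^0$ consists of the subschemes with barycenter $0$. The variety
$\Sm^0$ is irreducible of dimension $d(n-1)$ and contains
$\Pu_{n,d}$. We may assume $Z\in\Sm^0$.

Let $\nu\colon Y\to\Sm^0$ be the normalization. It is an isomorphism
over the locus of reduced subschemes, so we regard $Z$ as a point of
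$Y$. The action of $\C^*$ by dilations lifts to $Y$. Since $\nu$ is
finite, the limit $y=\lim_{t\to0}tZ$ exists in $Y$. By Sumihiro's
theorem \cite{Sum}, the fixed point $y$ has an invariant affine
neighborhood $U=\Spec\cA$, and $U$ necessarily contains $Z$. Write
$\cA=\bigoplus_{j\in\Z}\cA_j$, where $f(tz)=t^jf(z)$ for
$f\in\cA_j$.

Let $U^+\subset U$ be the open set where some homogeneous function of
positive degree does not vanish. The variety
$V=\Proj\bigoplus_{j\ge0}\cA_j$ is the geometric quotient of $U^+$ by
$\C^*$, and we have a projective morphism
\[
\pi\colon V\longrightarrow\Spec\cA_0 .
\]
A regular function on $V$ is an invariant rational function on $U$
which is integral over $\cA_0$. As $\cA$ is normal, it lies in
$\cA_0$. By Zariski's connectedness theorem, the fibers of $\pi$ are
connected.

Let $\bar y$ be the image of $y$ in $\Spec\cA_0$, and let
$F=\{z\in U\mid\lim_{t\to0}tz=y\}$. Thus $F$ is the closed set of
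points over $\bar y$ at which all homogeneous functions of negative
degree vanish. Suppose that $z\in U^+$ lies over $\bar y$, and choose
$f\in\cA_j$ with $j>0$ and $f(z)\ne0$. For $g\in\cA_{-i}$ with $i>0$,
we have $(f^ig^j)(z)=(f^ig^j)(y)=0$, so $g(z)=0$. It follows that
\[
\pi^{-1}(\bar y)=(F\setminus\{y\})/\C^* .
\]

The ideal $\ini(Z')$ is constant for $Z'\in F$ near $Z$. By
Lemma~\ref{tangent} and rigidity, $T_ZF$ consists of trivial motions
which fix the barycenter. These form a line. So $F$ is a smooth curve
near $Z$, and the orbit of $Z$ is open in $F$. Its complement in
$F\setminus\{y\}$ is closed and invariant in $U^+$, and therefore has
closed image in $V$. Since $\pi^{-1}(\bar y)$ is connected, it
consists of the image of $Z$ alone.

Now choose $f\in\cA_j$ with $j>0$ and $f(Z)\ne0$. The image under
$\pi$ of the zero locus of $f$ in $V$ is closed and misses $\bar y$.
Choose $h\in\cA_0$ which vanishes on this image and satisfies
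$h(y)\ne0$. Then the hypersurface
\[
H=\{z\in U\mid f(z)=0,\ h(z)\ne0\}
\]
contains $y$ and is disjoint from $U^+$. The homogeneous functions of
positive degree on $(\Aff^d)^{(n)}$ therefore vanish on $H$, which
means that $\nu(H)\subset\Pu_{n,d}$. Let $D$ be an irreducible
component of $H$ through $y$. Then $\nu(D)$ has dimension $d(n-1)-1$,
so by \eqref{bounds} its closure is a component of $\Pu_{n,d}$.

Finally, since $D\cap U^+=\emptyset$, the limit as $t\to\infty$
defines a morphism from $D$ to the fixed locus of $U$. On the Hilbert
scheme, this limit takes a subscheme supported at the origin to its
tangent cone. The Hilbert function is locally constant in flat
families of graded algebras. Hence all members of $\nu(D)$ have the
Hilbert function of $\nu(y)=\Spec R/\ini(Z)$.
\end{proof}

\section{Rigid sets for $d=3$}\label{sect_three}

In this section $d=3$. Let $\ell_1,\ldots,\ell_m$ be general
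polynomials of degree one. Let $\Pi_j$ be the plane $\ell_j=0$, and
put $u_j=1/\ell_j$. For a three-element subset
$T\subset\{1,\ldots,m\}$, the planes $\Pi_j$ with $j\in T$ meet in one
point $p_T$, which lies on none of the other planes. For any subset
$J$ put
\[
f_J=\prod_{j\notin J}\ell_j .
\]
We have $f_T(p_{T'})\ne0$ if and only if $T=T'$. Since
$\dim R_{\le m-3}=\binom m3$, every $g\in R_{\le m-3}$ satisfies the
interpolation formula of \cite{CY}:
\begin{equation}\label{lagrange}
g=\sum_{|T|=3}\frac{g(p_T)}{f_T(p_T)}\,f_T .
\end{equation}

Fix a decomposition $\{1,\ldots,m\}=A\sqcup B$ with $|A|=k<m$, and
integers $s_i$ for $i\in B$ such that
\begin{equation}\label{admissible}
4k+3\le s_i\le (m-4)/4 .
\end{equation}
These inequalities give $m\ge16k+16$, and hence
\begin{equation}\label{enough}
|B|-1\ge 15m/16\ge 2s_i+3\ge9 .
\end{equation}
For $i\in B$, choose a set $Q_i$ of $s_i$ points of $\Pi_i$ lying on
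no other plane. Put $Q_a=\emptyset$ for $a\in A$, and
$Q=\bigcup_iQ_i$. Define
\begin{equation}\label{defZ}
Z=\{p_T\mid T\not\subset A\}\cup Q,\qquad\text{so that}\qquad
|Z|=\binom m3-\binom k3+\sum_{i\in B}s_i .
\end{equation}
The data $(\ell_j,Q_i)$ are parametrized by an irreducible variety. We
may therefore impose finitely many non-empty open conditions on them at
once.

\begin{theorem}\label{th:rigid}
For general data, the set $Z$ in \eqref{defZ} is rigid, and
$R/\ini(Z)$ has socle degree $m-2$.
\end{theorem}

The proof rests on three lemmas. The first extracts linear equations
from the condition $\xi\in K(Z)$, and the other two are rank
statements for these equations. Given $x=(x_{q'})_{q'\in Q}\in\C^Q$
and two distinct indices $b,c$, put
\[
S_{bc}(x)=\sum_{q'\in Q_b}x_{q'}\,u_c(q')
+\sum_{q'\in Q_c}x_{q'}\,u_b(q').
\]
Given a motion $\xi$ and a triple $T=\{b,c,j\}\not\subset A$, we
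abbreviate
\[
\xi(bc;j)=\xi_{p_T}(\ell_j).
\]

\begin{lemma}\label{equations}
Let $\xi\in K(Z)$, $i\in B$ and $q\in Q_i$. There is a vector
$x^q\in\C^Q$ such that
\begin{align}
\bigl(\xi(bc;i)-\xi_q(\ell_i)\bigr)\,u_b(q)u_c(q)&=S_{bc}(x^q)
&&(b,c\ne i,\ b\ne c),\label{normal}\\
u_b(q)\sum_{j\ne i,b}\bigl(\xi(ib;j)-\xi_q(\ell_j)\bigr)\,u_j(q)
&=S_{ib}(x^q)&&(b\ne i).\label{planar}
\end{align}
\end{lemma}
\begin{proof}
Consider $f=\sum_{|J|=2}\alpha_Jf_J\in R_{\le m-2}$. It vanishes at
every $p_T$. It vanishes at a point $q'\in Q_b$ if and only if
\begin{equation}\label{stress}
\sum_{c\ne b}\alpha_{\{b,c\}}\,u_c(q')=0 .
\end{equation}
Assume \eqref{stress} for all $q'\in Q$. Then $\xi f=g|_Z$ for some
$g\in R_{\le m-3}$. By the Leibniz rule,
\[
\xi_z(f)=\sum_{|T|=3}\ \sum_{j\in T}
\alpha_{T\setminus j}\,\xi_z(\ell_j)\,f_T(z)\qquad(z\in Z).
\]
If $i\in T$, then $p_T\in Z$, and this formula gives
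$g(p_T)/f_T(p_T)=\sum_{j\in T}\alpha_{T\setminus j}\,
\xi_{p_T}(\ell_j)$. If $i\notin T$, then $f_T(q)=0$. Compute $g(q)$ by
\eqref{lagrange}, subtract $\xi_q(f)$, and divide by
$\prod_{j\ne i}\ell_j(q)$. The result is
\begin{equation}\label{master}
\sum_{T\ni i}\ \sum_{j\in T}\alpha_{T\setminus j}
\bigl(\xi_{p_T}(\ell_j)-\xi_q(\ell_j)\bigr)
\prod_{h\in T\setminus i}u_h(q)=0 .
\end{equation}
Thus the left side of \eqref{master}, as a linear form in $\alpha$,
vanishes wherever all the forms \eqref{stress} do. It is therefore a
linear combination of them, say with coefficients $x^q_{q'}$.
Comparing the coefficients of $\alpha_{\{b,c\}}$ and of
$\alpha_{\{i,b\}}$ gives \eqref{normal} and \eqref{planar}.
\end{proof}

Note that for $b,c\ne i$, the form $S_{bc}$ involves only the
coordinates indexed by $Q\setminus Q_i$.

\begin{lemma}\label{rank1}
For general data the following holds. Let $i\in B$, and let $q_1,q_2$
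be distinct points of $Q_i$. Suppose that
$x^1,x^2\in\C^{Q\setminus Q_i}$ and $\eta\in\C$ satisfy
\begin{equation}\label{system1}
\ell_b(q_1)\ell_c(q_1)\,S_{bc}(x^1)
-\ell_b(q_2)\ell_c(q_2)\,S_{bc}(x^2)=\eta
\end{equation}
for all pairs $\{b,c\}$ not containing $i$. Then $x^1=x^2=0$ and
$\eta=0$.
\end{lemma}
\begin{proof}
We must show that a certain matrix has independent columns. This is an
open condition, so it is enough to verify it in a limit, after
rescaling the rows. Fix general planes and a general $Q_i$. Then the
ratios $\ell_c(q_1)/\ell_c(q_2)$ with $c\ne i$ are distinct.

Arrange the $m-1$ indices other than $i$ in a circle. For
$b\in B\setminus i$, number the points of $Q_b$. To the $r$-th point
$q'$ assign the pairs $\{b,c_1\}$ and $\{b,c_2\}$, where $c_1$ and
$c_2$ come $2r-1$ and $2r$ steps after $b$. By \eqref{admissible}, we
have $2s_b+1<(m-1)/2$. So no pair is assigned twice, and some pair is
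not assigned at all.

Now put $q'=p_{\{b,c_1,c_2\}}+\tau v_{q'}$, where $v_{q'}$ is a
general vector parallel to $\Pi_b$, and let $\tau\to0$. For $c\ne b$,
the function $u_c(q')$ has a simple pole at $\tau=0$ if
$c\in\{c_1,c_2\}$, and is regular there otherwise. Multiply the
equations of the assigned pairs by $\tau$. At $\tau=0$, the two
equations assigned to $q'$ become non-zero multiples of
\[
\ell_b(q_1)\ell_c(q_1)\,x^1_{q'}
-\ell_b(q_2)\ell_c(q_2)\,x^2_{q'}=0\qquad(c=c_1,c_2).
\]
They force $x^1_{q'}=x^2_{q'}=0$. The equation of an unassigned pair
is regular at $\tau=0$, and it then gives $\eta=0$.
\end{proof}

For $i\in B$, let $L_i$ be the three-dimensional space of polynomials
of degree at most one on $\Pi_i$. Let
\[
E_i=\C+\sum_{a\in A}u_aL_i ,
\]
a space of rational functions on $\Pi_i$ of dimension $2k+1$. For
$e\in E_i$ and $a\in A$, let
$\operatorname{res}_ae\in L_i/\C\ell_a$ be the restriction of
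$\ell_ae$ to the line $\Pi_i\cap\Pi_a$. An element of $E_i$ is
constant if and only if all these residues vanish. Since
$s_i\ge2k+1$, restriction embeds $E_i$ in $\C^{Q_i}$ for general
$Q_i$.

\begin{lemma}\label{rank2}
For general data the following holds. Let $i\in B$. Let
$\theta_q\in L_i^*$ for $q\in Q_i$, and let $x_{qq'}\in\C$ for
distinct $q,q'\in Q_i$. Suppose that for every $b\in B\setminus i$ the
function
\begin{equation}\label{system2}
q\longmapsto\theta_q(\ell_b)
+\ell_b(q)^2\sum_{q'\in Q_i\setminus q}x_{qq'}\,u_b(q')
\end{equation}
on $Q_i$ belongs to $E_i$. Then all the $x_{qq'}$ vanish.
\end{lemma}
\begin{proof}
Put $N=\C^{Q_i}/E_i$. Formula \eqref{system2} defines a linear map
\[
\operatorname{Hom}(L_i,N)\oplus\C^{s_i(s_i-1)}
\longrightarrow N^{B\setminus i},
\]
and it suffices to show that this map is injective for general data.
Again we check this in a limit. Fix $\Pi_i$ and the $\ell_a$ with
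$a\in A$. Choose affine coordinates $v,w$ on $\Pi_i$, neither of which
is constant on any line $\Pi_i\cap\Pi_a$. Then fix a general $Q_i$.
The restrictions to $\Pi_i$ of the $\ell_b$ with $b\in B\setminus i$
are still at our disposal.

By \eqref{enough}, we may reserve two indices of $B\setminus i$ for
each $q'\in Q_i$ and have three left over. For the two indices
reserved for $q'$, take $\ell_b|_{\Pi_i}$ to be $\lambda+\tau$ and
$\mu+\tau$, where $\lambda=v-v(q')$ and $\mu=w-w(q')$. Neither
$\lambda$ nor $\mu$ vanishes at another point of $Q_i$. Take the
remaining $\ell_b$ general. Multiply the components with reserved
indices by $\tau$, and let $\tau\to0$.

Consider an element $(\theta,x)$ of the kernel of the limiting map.
For each $q'$, there are $e,e'\in E_i$ with
\[
\lambda(q)^2x_{qq'}=e(q),\qquad \mu(q)^2x_{qq'}=e'(q)
\qquad(q\in Q_i\setminus q').
\]
So $\mu^2e-\lambda^2e'$ vanishes on $Q_i\setminus q'$. It lies in
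$\mu^2E_i+\lambda^2E_i$, a space of dimension at most
$4k+2\le s_i-1$ which does not depend on the points of
$Q_i\setminus q'$. As these points are general,
$\mu^2e=\lambda^2e'$ identically.

On the line $\Pi_i\cap\Pi_a$, we obtain
$\mu^2\operatorname{res}_ae=\lambda^2\operatorname{res}_ae'$. Here
$\lambda$ and $\mu$ have degree one and distinct zeros, while the
residues have degree at most one. So both residues vanish. Hence $e$
and $e'$ are constants, and $\mu^2e=\lambda^2e'$ forces them to be
zero. Thus $x=0$. Three of the remaining $\ell_b$ form a basis of
$L_i$, and their components now give $\theta=0$ in
$\operatorname{Hom}(L_i,N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Let $\xi\in K(Z)$. We show in three steps that $\xi$ is trivial.

\smallskip\noindent
\emph{Step 1: each plane $\Pi_i$ with $i\in B$ moves parallel to
itself.} Take distinct $q_1,q_2\in Q_i$. For $q=q_1$ and $q=q_2$,
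multiply \eqref{normal} by $\ell_b(q)\ell_c(q)$, and subtract the two
results. We see that $x^{q_1}$ and $x^{q_2}$ satisfy \eqref{system1}
with $\eta=\xi_{q_2}(\ell_i)-\xi_{q_1}(\ell_i)$. By
Lemma~\ref{rank1}, they vanish outside $Q_i$. So $x^q$ is supported on
$Q_i$ for every $q\in Q_i$, and the right side of \eqref{normal} is
zero. Hence there is a constant $t_i$ with
\begin{equation}\label{parallel}
\xi_z(\ell_i)=t_i\qquad\text{for all }z\in Z\cap\Pi_i .
\end{equation}
Moreover, for $q\in Q_i$ and $b\ne i$, equation \eqref{planar} becomes
\begin{equation}\label{planar2}
\sum_{j\ne i,b}\bigl(\xi(ib;j)-\xi_q(\ell_j)\bigr)u_j(q)
=x^q_q+\ell_b(q)\sum_{q'\in Q_i\setminus q}x^q_{q'}\,u_b(q').
\end{equation}

\smallskip\noindent
\emph{Step 2: the equations in a plane which does not move.} Let
$i\in B$, and assume $t_i=0$. For $q\in Q_i$ and a polynomial $\ell$
of degree at most one, put
\[
y_q=x^q_q-\sum_{j\in B\setminus i}t_ju_j(q)
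+\sum_{j\ne i}\xi_q(\ell_j)u_j(q),\qquad
\theta_q(\ell)=y_q\,\ell(q)-\xi_q(\ell).
\]
We have $\theta_q(\ell_i)=0$, so $\theta_q\in L_i^*$. For
$b\in B\setminus i$, put
\[
e_b=\ell_b\sum_{a\in A}\xi(ib;a)\,u_a-t_b\in E_i .
\]
By \eqref{parallel}, $\xi(ib;j)=t_j$ whenever $j\in B$. Multiplying
\eqref{planar2} by $\ell_b(q)$ therefore gives
\[
e_b(q)=\theta_q(\ell_b)
+\ell_b(q)^2\sum_{q'\in Q_i\setminus q}x^q_{q'}\,u_b(q').
\]
By Lemma~\ref{rank2}, we have $x^q_{q'}=0$ for $q'\ne q$, and so
$e_b(q)=\theta_q(\ell_b)$.

The $\ell_b$ with $b\in B\setminus i$ span $L_i$, and $E_i$ embeds in
$\C^{Q_i}$. Hence there is a linear map $\Theta\colon L_i\to E_i$ with
$\Theta(\ell_b)=e_b$ for all these $b$. Fix $a\in A$. Write $\bar\ell$
for the class of $\ell$ in the two-dimensional space $L_i/\C\ell_a$,
and put $\rho=\operatorname{res}_a\circ\,\Theta$. Then
$\rho(\ell_b)=\xi(ib;a)\,\bar\ell_b$. So the quadratic form
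$\rho(\ell)\wedge\bar\ell$ on $L_i$ vanishes at all the $\ell_b$. By
\eqref{enough} there are at least six of them, and they are general,
so the form is zero. Polarizing, we find $\rho(\ell_a)=0$. Thus $\rho$
induces an endomorphism of $L_i/\C\ell_a$ which preserves every line,
that is, a scalar $\gamma_a$. We conclude that
\[
\xi(ib;a)=\gamma_a\qquad(b\in B\setminus i).
\]
Put $\Gamma=\sum_{a\in A}\gamma_au_a$. The identity
$e_b(q)=\theta_q(\ell_b)$ now reads
\begin{equation}\label{tb}
t_b=\xi_q(\ell_b)+\bigl(\Gamma(q)-y_q\bigr)\ell_b(q)
\qquad(b\in B,\ q\in Q_i),
\end{equation}
where for $b=i$ both sides are zero.

\smallskip\noindent
\emph{Step 3: conclusion.} After subtracting a translation from
$\xi$, we have $t_i=0$ for some $i\in B$. Choose $q\in Q_i$, and put
$\epsilon=\Gamma(q)-y_q$. By \eqref{tb}, the trivial motion
$z\mapsto\xi_q-\epsilon(z-q)$ takes $\ell_b$ to $t_b$ at every point
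of $\Pi_b$, for every $b\in B$. Subtracting it as well, we may assume
that $t_b=0$ for all $b\in B$.

Apply Steps 1 and 2 to this new motion and an arbitrary $i\in B$. The
$\ell_b$ with $b\in B$ span $R_{\le1}$, so \eqref{tb} gives
$\xi_q(\ell)+(\Gamma(q)-y_q)\ell(q)=0$ for all $\ell\in R_{\le1}$.
Taking $\ell=1$ yields $y_q=\Gamma(q)$, and then $\xi_q=0$, for every
$q\in Q_i$. Hence $x^q_q=y_q=\Gamma(q)$. For $b=a\in A$, equation
\eqref{planar2} now states that
\[
\sum_{a'\in A\setminus a}\xi(ia;a')\,u_{a'}
=\sum_{a'\in A}\gamma_{a'}u_{a'}
\]
on $Q_i$, and therefore in $E_i$. The $u_{a'}$ are linearly
independent. So $\gamma_a=0$ for every $a$, and consequently
$\xi(ia;a')=0$ for all $a\ne a'$. We have shown that
$\xi_{p_T}(\ell_j)=0$ whenever $i\in T$ and $j\in T$. Thus $\xi$
vanishes on $Z\cap\Pi_i$. These sets cover $Z$ as $i$ runs over $B$,
so $Z$ is rigid.

\smallskip
It remains to compute the socle degree. By \eqref{hilbfun}, it is the
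least $e$ for which $R_{\le e}\to\C^Z$ is surjective. For $i\in B$,
the plane $\Pi_i$ contains more than $\binom{m-1}2$ points of $Z$, so
$e>m-3$. On the other hand, the $f_T$ give arbitrary values at the
points $p_T$, while the $f_J$ with $|J|=2$ vanish at these points. The
latter give arbitrary values on $Q$ provided that the forms
\eqref{stress} are independent. A relation among these forms is a
vector $x\in\C^Q$ with $S_{bc}(x)=0$ for all $b,c$. By
Lemma~\ref{rank1} with $x^2=0$ and $\eta=0$, it vanishes outside $Q_i$
for every $i\in B$. Hence $x=0$, and $e=m-2$.
\end{proof}

\section{The dimension of $\Pu_{n,d}$ for $d\ge3$}\label{sect_dim}

The points $p_T$ with $T\subset A$ were omitted from \eqref{defZ} in
order to reach every large cardinality. The next lemma carries out the
count.

\begin{lemma}\label{count}
Let $m$ be sufficiently large, and let $n$ be an integer with
$0\le\binom m3-n\le10^{-6}m^3$. Then $k$ and the $s_i$ can be chosen
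to satisfy \eqref{admissible} and $|Z|=n$.
\end{lemma}
\begin{proof}
Put $\delta=\binom m3-n$. Let $k$ be the least non-negative integer
with $\binom k3\ge\delta+m^2/7$. Since $6\cdot32^3<10^6$, we have
$k\le m/32$ for large $m$. Put $\sigma=\binom k3-\delta$. By the
minimality of $k$,
\[
m^2/7\le\sigma\le m^2/7+\binom{k-1}2\le m^2/5 .
\]
Subject to \eqref{admissible}, the sum $\sum_{i\in B}s_i$ takes every
integer value between $(4k+3)(m-k)$ and
$\lfloor(m-4)/4\rfloor(m-k)$. For large $m$, the first number is at
most $(m/8+3)m\le m^2/7$, and the second is at least
$(m/4-2)\cdot31m/32\ge m^2/5$. So we can arrange
$\sum_is_i=\sigma$, and then $|Z|=n$ by \eqref{defZ}.
\end{proof}

\begin{theorem}\label{th:dimension}
There are absolute constants $n_0$ and $c>0$ with the following
property. For $d\ge3$ and $n\ge n_0$, we have
$\dim\Pu_{n,d}=d(n-1)-1$. Moreover, $\Pu_{n,d}$ has at least
$cn^{1/3}$ components of this dimension whose general members have
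pairwise distinct socle degrees.
\end{theorem}
\begin{proof}
Consider the integers $m$ with $n\le\binom m3\le(1+10^{-6})n$. Their
number is asymptotic to a positive constant times $n^{1/3}$. For large
$n$, Lemma~\ref{count} applies to each of them. By
Theorem~\ref{th:rigid} and Lemma~\ref{embed}, each such $m$ gives a
rigid set $Z\subset\Aff^d$ of $n$ points for which $R/\ini(Z)$ has
socle degree $m-2$. Now apply Theorem~\ref{th:criterion} and the upper
bound in \eqref{bounds}.
\end{proof}

\begin{example}
Take $m=16$, $k=0$ and $s_i=3$ for all $i$. Then $n=560+48=608$.
Theorems~\ref{th:criterion} and~\ref{th:rigid} give
$\dim\Pu_{608,3}=1820$, whereas the curvilinear locus has dimension
$1214$.
\end{example}

Theorem~\ref{th:dimension} has a consequence in commutative algebra.
Let $\mathcal J\subset R^{\otimes n}$ be the ideal generated by the
$S_n$-alternating polynomials, and let $\mathfrak p$ be the ideal of
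the small diagonal in $(\Aff^d)^n$. For $d=2$, Haiman \cite{Hai}
proved that $\mathcal J^r$ is the intersection of the $r$-th powers of
the ideals of the pairwise diagonals. In particular, it is integrally
closed and has no embedded primes.

\begin{corollary}
Let $d\ge3$ and $n\ge n_0$. Then $\mathfrak p$ is an associated prime
of the integral closure of $\mathcal J^r$ for all large $r$.
\end{corollary}
\begin{proof}
For large $N$, the ideal $\mathcal J$ is generated by the determinants
$\det(g_i(z_j))$ with $g_1,\ldots,g_n\in R_{\le N}$, and the Hilbert
scheme embeds in the Grassmannian of $n$-dimensional quotients of
$R_{\le N}$. These determinants are the Pl\"ucker coordinates of the
reduced subscheme $\{z_1,\ldots,z_n\}$. So the blow-up of $\mathcal J$
is the closure of the graph of the rational map
$(\Aff^d)^n\dashrightarrow\Sm_n(\Aff^d)$. It lies in the fiber product
over $(\Aff^d)^{(n)}$, and hence is finite and surjective over
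$\Sm_n(\Aff^d)$. Its fibers over the small diagonal are therefore
translates of $\Pu_{n,d}$.

It follows that $\mathcal J_{\mathfrak p}$ has analytic spread
$\dim\Pu_{n,d}+1=d(n-1)$, which is the height of $\mathfrak p$. In a
regular local ring, the maximal ideal is associated to the integral
closures of all large powers of an ideal whose analytic spread equals
the dimension \cite[\S5.4]{HS}.
\end{proof}

\section{Failure of stabilization of $\Sm_n(X)$}\label{sect_stab}

Let $X$ be a smooth irreducible quasi-projective variety of dimension
$d\ge3$. Let $C_n\subset\Sm_n(X)$ be the open set of reduced
subschemes, and let $\partial_n$ be its complement. Denote by
$\beta_n$ the number of irreducible components of $\partial_n$ of
dimension $nd-1$.

\begin{theorem}\label{th:boundary}
There is an absolute constant $c'>0$ such that
$\beta_n\ge c'n^{4/3}$ for all $n\ge2n_0$.
\end{theorem}
\begin{proof}
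The smoothability of a finite subscheme of a smooth variety depends
only on the abstract scheme, and it can be tested on each connected
component \cite{BJ}. So a choice of local coordinates at $x\in X$
identifies the smoothable subschemes of length $j$ supported at $x$
with $\Pu_{j,d}$.

Let $n_0\le j\le n$, and let $e$ be one of the socle degrees which
Theorem~\ref{th:dimension} provides for length $j$. Let
$D_{j,e}\subset\partial_n$ consist of the disjoint unions of $n-j$
reduced points with a smoothable local scheme of length $j$ and socle
degree $e$. This is a constructible set. It maps onto a stratum of
$X^{(n)}$ of dimension $d(n-j+1)$, with fibers of dimension
$d(j-1)-1$. Hence $\dim D_{j,e}=nd-1$, and $D_{j,e}$ contains a dense
open subset of some component of $\partial_n$ of that dimension. The
sets $D_{j,e}$ are pairwise disjoint. Therefore
$\beta_n\ge\sum_{j=n_0}^ncj^{1/3}\ge c\,(n/2)^{4/3}$.
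\end{proof}

Recall that the virtual Poincar\'e polynomial of a variety $Y$ is
\[
w(Y)=\sum_{i,j}(-1)^i\dim\operatorname{gr}^W_jH^i_c(Y)\;t^j .
\]
Its degree is $2\dim Y$, and its leading coefficient is the number of
components of $Y$ of maximal dimension. It extends to a continuous
ring homomorphism $\widehat{\mathcal M}\to\Z((t^{-1}))$ with
$w(\mathbb L)=t^2$. If $w(X)=\sum_jw_jt^j$, then Macdonald's formula,
in the form given in \cite{Che}, states that
\begin{equation}\label{macdonald}
\sum_{n\ge0}w(X^{(n)})\,z^n=\prod_{j=0}^{2d}(1-t^jz)^{-w_j}.
\end{equation}

\begin{theorem}\label{th:unstable}
Let $X$ be as above.
\begin{enumerate}
\item[{\rm (i)}] The coefficient of $t^{-2}$ in
$t^{-2nd}\,w(\Sm_n(X))$ tends to infinity with $n$. In particular,
$[\Sm_n(X)]\,\mathbb L^{-nd}$ has no limit in $\widehat{\mathcal M}$.
\item[{\rm (ii)}] If $X$ is projective, then $H^{2nd-2}(\Sm_n(X))$ and
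$IH^2(\Sm_n(X))$ both have dimension at least $\beta_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The complement of $C_n$ in $X^{(n)}$ has dimension at most
$nd-3$. By the additivity of $w$,
\[
t^{-2nd}\,w(\Sm_n(X))=t^{-2nd}\,w(X^{(n)})+\beta_nt^{-2}+O(t^{-3}).
\]
Since $w_{2d}=1$, formula \eqref{macdonald} shows that
$t^{-2nd}w(X^{(n)})$ converges in $\Z[[t^{-1}]]$ to
$\prod_{j<2d}(1-t^{j-2d})^{-w_j}$. The assertion now follows from
Theorem~\ref{th:boundary}.

(ii) We have an exact sequence of mixed Hodge structures
\[
H^{2nd-2}(\Sm_n(X))\longrightarrow H^{2nd-2}(\partial_n)
\longrightarrow H_c^{2nd-1}(C_n).
\]
The middle term has dimension $\beta_n$ and is pure of weight
$2nd-2$. By the dimension bound used in (i), the last term equals
$H^{2nd-1}(X^{(n)})=H^{2nd-1}(X^n)^{S_n}$, which is pure of weight
$2nd-1$. So the first map is surjective, and
$\dim\operatorname{gr}^W_{2nd-2}H^{2nd-2}(\Sm_n(X))\ge\beta_n$.

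For a complete variety $Y$, the kernel of $H^i(Y)\to IH^i(Y)$ is
$W_{i-1}H^i(Y)$, by a theorem of Weber \cite{Web}. Hence
$\dim IH^{2nd-2}(\Sm_n(X))\ge\beta_n$. Poincar\'e duality for
intersection cohomology gives the same bound for $IH^2$.
\end{proof}

\begin{remark}
The constant $n_0$ given by our construction is very large, and we
have not determined the least $n>2$ with
$\dim\Pu_{n,3}=3n-4$. Also, since $\Sm_n(X)$ is singular,
Theorem~\ref{th:unstable} does not decide whether its ordinary Betti
numbers in a fixed low degree stabilize.
\end{remark}

\end{document}
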